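\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathcal D}
\newcommand{\Span}{\operatorname{Span}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title{A radial isotropy approach to excluded line minors and ordinary lines in complex space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study extremal problems for complex-representable matroids by viewing a set of vectors as a quiver representation. Extremal sets turn out to be stable, so they can be put in radial isotropic position.

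We prove that a simple complex-representable matroid of rank $r$ with no $U_{2,t+3}$-minor has at most $t\binom r2+r$ elements, for all $r$ and $t$. For $r\geq5$, only the cyclic Dowling geometry attains the bound; this uniqueness fails in rank four. Geelen, Nelson, and Walsh had obtained the bound and its equality case for $r$ very large in terms of $t$, while the best bound known to us in all ranks was $O(tr^4)$. It follows that a $\Delta$-modular matrix of rank $r$ has $O(\Delta r^2)$ distinct columns. We also show that $n$ points of $\CC^3$, at most $n-k$ of which are coplanar, span at least $kn/40$ ordinary lines. This answers the complex case of a question of Basit, Dvir, Saraf, and Wolf.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Our starting point is the excluded line problem, a basic question of extremal matroid theory (see \cite{Kun93}): how many elements can a simple complex-representable matroid of rank $r$ have if it has no $U_{2,t+3}$-minor? Here $U_{2,m}$ is the line with $m$ points. The case $t=1$ is Heller's theorem on totally unimodular matrices \cite{Hel57}. For larger $t$, the answer controls the number of columns of a matrix with bounded subdeterminants or bounded circuit imbalance, and hence the number of variables in the corresponding integer and linear programs.

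The natural candidate for the maximum is the \emph{cyclic Dowling geometry} \cite{Dow73}
$$
\D_r(t)=\{e_1,\ldots,e_r\}\cup\{e_i-\zeta e_j \mid i<j,\ \zeta^t=1\}\subseteq\CC^r .
$$
Contracting any of its elements and simplifying gives $\D_{r-1}(t)$, so it has no $U_{2,t+3}$-minor. Its size is
$$
f(r):=t\binom r2+r.
$$
In their memoir \cite{GNW24}, Geelen, Nelson, and Walsh proved that $\D_r(t)$ is the unique largest example once $r$ is large enough in terms of $t$. Their argument uses matroid structure theory and needs $r$ to be at least doubly exponential in $t$. More recently, Dadush, Eisenbrand, Pinchasi, Rothvoss, and Singer \cite{DEPRS25} used design matrices to prove the bound $O(tr^4)$ for all $r$ and $t$. We close the gap between these two results.

A second problem concerns \emph{ordinary lines}, the lines containing exactly two points of a given set. Kelly \cite{Kel86} showed that a finite set which affinely spans $\CC^3$ has one. Basit, Dvir, Saraf, and Wolf \cite{BDSW19} found $3n/2$ of them for $n\geq 24$ points, unless $n-1$ of the points are coplanar. They obtained a quadratic bound in dimension four, and asked whether one holds in dimension three when no plane contains too many points. De Zeeuw \cite{dZ18} answered this over $\RR$. To our knowledge, the complex case has remained open.

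We approach both problems from the point of view of Chindris and Ismaeel \cite{CI21}. They regard a frame as a representation of a star-shaped quiver, and they put it in radial isotropic position whenever the weight lies in the relative interior of its orbit polytope. For vectors, this goes back to Barthe \cite{Bar98} and Forster \cite{For02}. The translation we need is as follows.

\begin{center}
\begin{tabular}{|l||l|}
\hline
\textbf{\emph{Matroid theory}} & \textbf{\emph{Quiver invariant theory}}\\
\hline\hline
Represented matroids & Representations of a star-shaped quiver\\
\hline
Base polytopes & Orbit polytopes\\
\hline
Matroids denser than all their proper flats & Stable representations for the uniform weight\\
\hline
Unit-norm tight frames & Critical representations\\
\hline
\end{tabular}
\end{center}

\noindent
The third row is what makes the method work. Since $f(r)/r$ increases with $r$, induction on the rank shows that an extremal matroid is stable.

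\subsection{Our results}
The first theorem solves the excluded line problem in every rank.

\begin{theorem}[\textbf{Excluding a line}]\label{main-thm}
Let $r$ and $t$ be positive integers, and let $M$ be a simple matroid of rank $r$ which is representable over $\CC$ and has no $U_{2,t+3}$-minor.
\begin{enumerate}
\item (\textbf{The sharp bound}) $M$ has at most $t\binom r2+r$ elements.
\item (\textbf{The extremal matroids}) If $r\geq5$, $t\geq2$, and equality holds, then $M$ is isomorphic to $\D_r(t)$.
\end{enumerate}
\end{theorem}

For $t=1$ the equality case is classical (see \cite{Oxl11}). The condition $r\geq5$ cannot be weakened, by Remark \ref{witting-rmk}. The theorem holds over any field of characteristic zero, because the entries of a representing matrix generate a subfield that embeds in $\CC$.

Part (1) combines the stability of extremal matroids with an inequality of de Borbon and Panov \cite{dBP24,dBP26}, recalled in Lemma \ref{lines-lemma}. In rank three that inequality is due to Langer \cite{Lan03}, and Han \cite{Han17} applied it to the weak Dirac problem. Part (2) comes from a study of the geometry forced by equality.

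Next we turn to matrices. An integer matrix with $r$ rows and rank $r$ is \emph{$\Delta$-modular} if its $r\times r$ minors are at most $\Delta$ in absolute value. The \emph{circuit imbalance} of a real matrix is the least $\kappa\geq1$ such that $|x_i|\leq\kappa|x_j|$ whenever $x$ is a non-zero kernel vector of minimal support and $x_j\neq0$.

\begin{theorem}[\textbf{Column bounds}]\label{column-thm}
Let $A$ be an $r\times n$ matrix of rank $r$ without zero columns.
\begin{enumerate}
\item Suppose $A$ is $\Delta$-modular, and let $p\leq2\Delta$ be the least prime greater than $\Delta$. If no two columns are parallel, then $n\leq(p-1)\binom r2+r$. If no two columns are equal up to sign, then
$$
n\leq(p-1)\binom r2+r+4\Delta .
$$
\item Suppose $A$ is real with circuit imbalance $\kappa$. If no two columns are parallel, then $n\leq2\kappa r^2$.
\end{enumerate}
\end{theorem}

The earlier bounds valid for all parameters are $O(\Delta^2r^2)$ \cite{LPSX23} and $O(\Delta r^4)$ \cite{AS24} in part (1), and $O(\kappa r^4)$ \cite{DEPRS25} in part (2). For fixed $\Delta$ and sufficiently large $r$, the bound of \cite{PSWX24} on non-parallel columns is better than ours.

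Our last theorem settles the question about ordinary lines. We write $t_2(E)$ for the number of ordinary lines of $E$.

\begin{theorem}[\textbf{Ordinary lines in complex space}]\label{ordinary-thm}
Let $E$ be a set of $n$ points of $\PP^3(\CC)$.
\begin{enumerate}
\item If every plane contains fewer than $3n/4$ points of $E$ and every line contains fewer than $n/2$, then $t_2(E)\geq n^2/40+n$.
\item If every plane contains at most $n-k$ points of $E$, where $k\geq1$, then $t_2(E)\geq kn/40$.
\end{enumerate}
\end{theorem}

Both bounds have the right order of magnitude; see Remark \ref{ordinary-rmk}.

\section{Background on Radial Isotropy}

A \emph{configuration} of rank $r$ is a finite set $E$ of pairwise non-parallel non-zero vectors spanning an $r$-dimensional complex vector space. Its elements are called \emph{points}, and we rescale them freely. A \emph{flat} is a subset $F\subseteq E$ with $F=E\cap\Span(F)$, and $\rk F=\dim\Span(F)$. \emph{Lines} and \emph{planes} are the flats of rank two and three. A \emph{cover} of $F$ is a flat of rank $\rk F+1$ that contains $F$. Every point outside $F$ lies in exactly one cover.

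The \emph{contraction} $E/F$ is obtained by mapping $E\setminus F$ to $\Span(E)/\Span(F)$ and keeping one vector from each parallel class. Its points correspond to the covers of $F$.

We call $E$ \emph{$t$-bounded} if its matroid has no $U_{2,t+3}$-minor. This means that every flat of rank $r-2$ has at most $t+2$ covers (see \cite[Chapter 3]{Oxl11}). Flats and contractions of $t$-bounded configurations are $t$-bounded.

Suppose a Hermitian inner product has been chosen, and normalize the points to be unit vectors. We write $P_v$ and $P_F$ for the orthogonal projections onto $\CC v$ and $\Span(F)$, and we set
$$
S_F=\sum_{v\in F}P_v,\qquad s(u,v)=|\langle u,v\rangle|^2=\Tr(P_uP_v).
$$

\begin{definition}[\textbf{Stability, isotropy, and tight lines}]
Let $E$ have $n$ points and rank $r$.
\begin{enumerate}
\item $E$ is \emph{stable} if $|F|/\rk F<n/r$ for every flat $F$ with $0<\rk F<r$.
\item $E$ is in \emph{radial isotropic position} if $S_E=\frac nr I$.
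\item A line $L$ is \emph{tight} if $S_L=\frac{|L|}2P_L$.
\end{enumerate}
\end{definition}

The two points of a tight two-point line are orthogonal. On a tight three-point line $\{u,v,w\}$ we have $s(u,v)+s(u,w)=\frac12$, and likewise at $v$ and $w$. Hence all three values of $s$ are $\frac14$.

In the language of \cite{CI21}, stability places the weight $(r/n,\ldots,r/n)$ in the interior of the orbit polytope. The next statement is the complex form of the Radial Isotropy Theorem. We include the proof, which uses the same function as \cite{Bar98} and \cite[Section 5]{CI21}.

\begin{prop}[\textbf{Radial Isotropy}]\label{iso-prop}
A stable configuration is in radial isotropic position for some Hermitian inner product.
\end{prop}

\begin{proof}
Let $E=\{v_1,\ldots,v_n\}\subseteq\CC^r$. For $x\in\RR^n$, put
$$
Q(x)=\sum_i e^{x_i}v_iv_i^*,\qquad \Phi(x)=\log\det Q(x)-\frac rn\sum_i x_i .
$$
Adding a constant to all the $x_i$ does not change $\Phi$. By the Cauchy--Binet formula, there is a constant $C$ such that $\log\det Q(x)\geq C+\sum_{i\in B}x_i$ for every $x$ and every set $B$ indexing a basis.

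Given $x$, relabel so that $x_1\geq\cdots\geq x_n$, and let $r_j=\dim\Span(v_1,\ldots,v_j)$. Choosing $B$ greedily and summing by parts gives
$$
\Phi(x)\geq C+\sum_{j=1}^{n-1}\Bigl(r_j-\frac{jr}n\Bigr)(x_j-x_{j+1}).
$$
Each coefficient $r_j-jr/n$ is positive: this follows from stability when $r_j<r$, and from $j<n$ when $r_j=r$. Each coefficient is therefore at least $1/n$, so $\Phi(x)\geq C+(\max x_i-\min x_i)/n$. Thus $\Phi$ attains its minimum at some $x$.

Let $w_i=Q(x)^{-1/2}v_i$. The vanishing of the gradient says that $e^{x_i}\|w_i\|^2=r/n$ for all $i$. Consequently $I=\sum_ie^{x_i}w_iw_i^*=\frac rn\sum_iP_{w_i}$, and we pull back the standard inner product by $Q(x)^{-1/2}$.
\end{proof}

The following inequality, its equality case, and this proof are due to de Borbon and Panov \cite{dBP24,dBP26}.

\begin{lemma}[\textbf{Counting lines}]\label{lines-lemma}
Let $E$ be a configuration of $n$ points and rank $r\geq2$ in radial isotropic position. The average number of lines through a point of $E$ is at least
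$$
\Bigl(1-\frac2r\Bigr)n+1,
$$
with equality if and only if every line is tight.
\end{lemma}

\begin{proof}
For a line $L$, the positive semi-definite operator $S_L$ has rank two and trace $|L|$. So $\Tr(S_L^2)\geq|L|^2/2$, with equality exactly when $L$ is tight. Two distinct points lie on a unique line, and therefore
$$
\frac{n^2}r=\Tr(S_E^2)=n+\sum_L\bigl(\Tr(S_L^2)-|L|\bigr)\geq n+\sum_L\Bigl(\frac{|L|^2}2-|L|\Bigr).
$$
Since $\sum_L|L|(|L|-1)=n(n-1)$, this is equivalent to $\sum_L|L|\geq(1-2/r)n^2+n$.
\end{proof}

\section{The excluded line problem in every rank}

Fix $t\geq1$. A $t$-bounded configuration of rank $r$ is called \emph{extremal} if it has $f(r)$ points. We prove Theorem \ref{main-thm}(1) together with the information about equality that will be needed later.

\begin{prop}\label{bound-prop}
A $t$-bounded configuration $E$ of rank $r$ has at most $f(r)$ points. If $E$ is extremal and $r\geq3$, then:
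\begin{enumerate}
\item there is an inner product for which $E$ is in radial isotropic position and every line is tight;
\item every flat of rank $j\leq r-2$ has exactly $f(r-j)$ covers.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $r$. The bound is clear for $r\leq2$, since $f(1)=1$ and $f(2)=t+2$. Let $r\geq3$ and suppose that $n=|E|\geq f(r)$. For a flat $F$ of rank $0<j<r$, the induction hypothesis gives
$$
\frac{|F|}j\leq1+\frac{t(j-1)}2<1+\frac{t(r-1)}2\leq\frac nr .
$$
So $E$ is stable, and we put it in radial isotropic position by Proposition \ref{iso-prop}.

The number of lines through a point $v$ is $|E/v|$, which is at most $f(r-1)$ by induction. Lemma \ref{lines-lemma} now yields $(1-2/r)n+1\leq f(r-1)$, that is,
$$
n\leq\frac r{r-2}\left(t\binom{r-1}2+r-2\right)=t\binom r2+r.
$$
Hence $n=f(r)$ and equality holds at every step. In particular, all lines are tight and each $E/v$ is extremal. Contracting the points of a basis of a flat one at a time gives (2).
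\end{proof}

\section{Extremal configurations}

In this section $E$ is an extremal configuration of rank $r\geq4$, equipped with an inner product as in Proposition \ref{bound-prop}(1). The proof of Theorem \ref{main-thm}(2) rests on three lemmas. We state them first and prove them at the end of the section.

Call a flat \emph{connected} if the graph joining its non-orthogonal pairs of points is connected. A line is connected exactly when it has at least three points. For a connected flat $F$ of rank $j\geq2$, define $\tau(F)$ by
$$
|F|=\tau(F)\binom j2+j .
$$
For a line, $\tau(L)=|L|-2$. Proposition \ref{bound-prop} gives $\tau(F)\leq t$.

\begin{lemma}\label{flats-lemma}
Let $F$ be a connected flat of rank $j\geq2$.
\begin{enumerate}
\item We have $S_F=\frac{|F|}jP_F$. For each $v\in F$, the lines $L\subseteq F$ through $v$ satisfy
$$
\sum_L(|L|-2)=\tau(F)(j-1),
$$
and there are $\tau(F)\binom{j-1}2+j-1$ of them. In particular, $\tau(F)$ is an integer when $F$ is a plane.
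\item Suppose $j\leq r-2$. Every disconnected cover of $F$ has the form $F\cup\{x\}$ with $x\perp F$. The connected covers $G_1,\ldots,G_c$ satisfy $\tau(G_i)\geq\tau(F)$ and
\begin{equation}\label{covers-eqn}
\sum_{i=1}^c\tau(G_i)=(r-j)t,\qquad (c-1)\,\tau(F)=(r-j-1)t .
\end{equation}
\item If $j\leq r-2$ and $\tau(F)>t/2$, then $\tau(F)=t$.
\end{enumerate}
\end{lemma}

By part (1), a connected flat $G$ of rank four with $\tau(G)=t$ is itself extremal, in radial isotropic position, and has only tight lines. So part (2) also applies with $G$ in place of $E$.

\begin{lemma}\label{triangle-lemma}
Let $\Pi$ be a connected plane containing a line $L$ with $\tau(L)=\tau(\Pi)\geq2$. Then there are pairwise orthogonal points $a_1,a_2\in L$ and $p\in\Pi$ such that the lines $pa_1$ and $pa_2$ each have $|L|$ points.
\end{lemma}

We call $p$ the \emph{pole} of $L$ in $\Pi$. It spans the orthogonal complement of $L$ in $\Span(\Pi)$.

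\begin{lemma}\label{short-lemma}
Suppose every line of $E$ has at most three points. If $\Pi$ is a connected plane with $\tau(\Pi)\geq2$, then $\tau(\Pi)=2$, and $\tau(G)=7/3$ for every connected cover $G$ of $\Pi$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main-thm}(2)]
Let $r\geq5$ and $t\geq2$. Choose a longest line $L$ and set $\lambda=|L|-2$. Each point lies on $f(r-1)<f(r)-1$ lines, so $\lambda\geq1$.

\smallskip
\noindent\emph{Step 1: $\lambda=t$.} Suppose that $\lambda<t$. Then $\lambda\leq t/2$ by Lemma \ref{flats-lemma}(3). By \eqref{covers-eqn}, the $c$ connected planes containing $L$ satisfy
$$
\sum\tau(\Pi)=(r-2)t>\lambda+(r-3)t=c\lambda .
$$
So one of them, say $\Pi$, has $\tau(\Pi)\geq\lambda+1$. Since $r\geq5$, we can pass to connected covers until we reach a connected flat $F\supseteq\Pi$ of rank $r-2$. It satisfies $\tau(F)\geq\lambda+1$.

By \eqref{covers-eqn}, $F$ has $k+1$ connected covers, where $k=t/\tau(F)$ is a positive integer. Its other $t+1-k$ covers give distinct points of $E$ in the two-dimensional space $\Span(F)^\perp$. Hence $t+1-k\leq\lambda+2$, and so
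\begin{equation}\label{small-eqn}
k\lambda\leq k(\tau(F)-1)=t-k\leq\lambda+1 .
\end{equation}

\noindent\emph{Case 1: $\lambda\geq2$.} By \eqref{small-eqn}, $k=1$ and $2\lambda\leq t\leq\lambda+2$. Thus $\lambda=2$ and $t=4$. Since $\tau(\Pi)\geq3$, Lemma \ref{flats-lemma}(3) gives $\tau(\Pi)=4$. Let $G$ be a connected cover of $\Pi$. Then $\tau(G)=4$, so $G$ is extremal of rank four.

Within $G$, the line $L$ has six covers. By \eqref{covers-eqn}, three are connected, and their values of $\tau$ are at least $2$ and add up to $8$. These values must be $4,2,2$. The two planes with $\tau=2$ contain poles of $L$, by Lemma \ref{triangle-lemma}. Each of the three disconnected covers also contains a point orthogonal to $L$. These five points are distinct and lie in the two-dimensional space $\Span(G)\cap\Span(L)^\perp$. This contradicts $\lambda=2$.

\smallskip
\noindent\emph{Case 2: $\lambda=1$.} By \eqref{small-eqn}, $k\leq2$ and $t\leq k+2\leq4$. Lemma \ref{short-lemma} and \eqref{covers-eqn}, applied to $\Pi$, give
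$$
\frac73\Bigl(1+\frac{(r-4)t}2\Bigr)=(r-3)t,\qquad\text{that is,}\qquad t(10-r)=14 .
$$
This has no solution with $t\in\{2,3,4\}$ and $r\geq5$.

\smallskip
\noindent\emph{Step 2: $E$ lies on the edges of a simplex.} Call a line \emph{full} if it has $t+2$ points. We first make an observation about a connected flat $G$ of rank four with $\tau(G)=t$:
\begin{equation}\label{perp-eqn}
\text{if $K\subseteq G$ is a full line, then $G\cap\Span(K)^\perp$ is a full line.}
\end{equation}
Indeed, by \eqref{covers-eqn}, $K$ has two connected covers in $G$, both with $\tau=t$. Each contains a pole of $K$. The other $t$ covers supply $t$ further points orthogonal to $K$.

By Step 1, $L$ is full. It lies on $r-2$ connected planes $\Pi_3,\ldots,\Pi_r$, all with $\tau=t$. Let $e_i$ be the pole of $L$ in $\Pi_i$. For $i\neq j$, the flat $G_{ij}$ spanned by $\Pi_i\cup\Pi_j$ has rank four. It is connected because it has a connected spanning subset, and so $\tau(G_{ij})=t$. By \eqref{perp-eqn}, the line $e_ie_j$ is full.

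Now $e_i$ lies on three full lines of $G_{ij}$, namely $e_ie_j$ and two lines of $\Pi_i$. By Lemma \ref{flats-lemma}(1), all other lines of $G_{ij}$ through $e_i$ have two points. So $e_i$ is orthogonal to every point of $\Pi_j\setminus(L\cup\{e_j\})$. These points together with $L$ span $\Pi_j$, and hence $e_i\perp e_j$.

Let $e_1,e_2\in L$ be the points given by Lemma \ref{triangle-lemma} for $\Pi_3$. Then $e_1,\ldots,e_r$ is an orthonormal basis, and the lines $e_1e_2$, $e_1e_3$, $e_2e_3$ are full. For $i\geq4$, applying \eqref{perp-eqn} in $G_{3i}$ to $e_2e_3$ and $e_1e_3$ shows that $e_1e_i$ and $e_2e_i$ are full. So all $\binom r2$ lines $e_ie_j$ are full. Together they contain $f(r)$ points, which is all of $E$.

\smallskip
\noindent\emph{Step 3: identifying the group.} For $i\neq j$, let $\Gamma_{ij}$ be the set of $\gamma\in\CC^\times$ such that $e_i-\gamma e_j$ is parallel to a point of $E$. Then $|\Gamma_{ij}|=t$ and $\Gamma_{ji}=\Gamma_{ij}^{-1}$.

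Let $i,j,l$ be distinct, and take $\gamma\in\Gamma_{ij}$ and $\gamma'\in\Gamma_{jl}$. The points $e_i-\gamma e_j$ and $e_j-\gamma'e_l$ are not orthogonal, so their line has a third point. By Step 2, that point has at most two non-zero coordinates, so it is $e_i-\gamma\gamma'e_l$. Therefore $\Gamma_{ij}\Gamma_{jl}\subseteq\Gamma_{il}$.

Rescale $e_2,\ldots,e_r$ so that $1\in\Gamma_{1j}$ for all $j\geq2$. The inclusions just proved show that every $\Gamma_{ij}$ contains $1$, that all these sets coincide, and that their common value is closed under multiplication. It is thus the group of $t$-th roots of unity, and $E=\D_r(t)$.
\end{proof}

It remains to prove the three lemmas.

\begin{proof}[Proof of Lemma \ref{flats-lemma}]
(1) The first argument is familiar from the theory of Dunkl connections \cite{CHL05}. The lines of $F$ through $v$ partition $F\setminus\{v\}$ and are tight, so
$$
S_Fv=\Bigl(1+\frac12\sum_L(|L|-2)\Bigr)v .
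$$
As $S_F$ is Hermitian, non-orthogonal points of $F$ have the same eigenvalue. By connectedness, $S_F$ is a scalar on $\Span(F)$. Taking traces, this scalar is $|F|/j=1+\tau(F)(j-1)/2$, which gives the formula for $\sum_L(|L|-2)$. Subtracting it from $\sum_L(|L|-1)=|F|-1$ gives the number of lines.

\smallskip
\noindent(2) For a cover $G$, let $p_G$ be a unit vector of $\Span(G)$ orthogonal to $F$. Suppose $G$ is disconnected. Then $F$ lies in one component, and any point $x$ outside that component is parallel to $p_G$. The component containing $F$ is orthogonal to $x$, so it lies in $\Span(F)$. Thus $G=F\cup\{x\}$.

If $G$ is connected, a point of $G\setminus F$ lies on at least $|F|$ lines of $G$. By part (1), it lies on exactly $\tau(G)\binom j2+j$. Hence $\tau(G)\geq\tau(F)$.

We now compute the trace of $S_E$ on $\Span(F)^\perp$. A cover $G$ contributes $\sum_{v\in G}s(v,p_G)$. This equals $1$ if $G$ is disconnected, and $|G|/(j+1)=1+j\tau(G)/2$ if $G$ is connected. There are $f(r-j)$ covers, so
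$$
\frac j2\sum_{i=1}^c\tau(G_i)=(r-j)\frac{f(r)}r-f(r-j)=\frac{(r-j)jt}2 .
$$
This is the first identity in \eqref{covers-eqn}.

For the second, count the points outside $F$, subtracting one for each cover:
$$
f(r)-|F|-f(r-j)=\sum_{i=1}^c\bigl(|G_i|-|F|-1\bigr).
$$
The left side equals $tj(r-j)+(t-\tau(F))\binom j2$. By the first identity, the right side equals $(r-j)t\binom{j+1}2-c\,\tau(F)\binom j2$. Cancelling $tj(r-j)$ and dividing by $\binom j2$ gives $(c-1)\tau(F)=(r-j-1)t$.

\smallskip
\noindent(3) We use downward induction on $j$. For $j=r-2$, the ratio $t/\tau(F)=c-1$ is a positive integer smaller than $2$, so it equals $1$. For $j<r-2$, all connected covers have $\tau>t/2$, and hence $\tau=t$. Then \eqref{covers-eqn} gives $c=r-j$ and $\tau(F)=t$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{triangle-lemma}]
Write $\tau=\tau(\Pi)$ and $Y=\Pi\setminus L$, so that $|Y|=2\tau+1$. Each point of $\Pi$ lies on $\tau+2=|L|$ lines of $\Pi$. It follows that every line of $\Pi$ contains a point of $L$ and has at most $\tau+2$ points.

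Let $\ell$ range over the $(\tau+1)(\tau+2)$ lines of $\Pi$ other than $L$, and set $m_\ell=|\ell\cap Y|$. Then $1\leq m_\ell\leq\tau+1$. The $\tau+1$ such lines through a point of $L$ partition $Y$, and each pair in $Y$ lies on one of the lines $\ell$. Hence
$$
\sum_\ell(m_\ell-1)=\tau(\tau+2),\qquad \sum_\ell m_\ell(m_\ell-1)=2\tau(2\tau+1).
$$
From these we get $\sum_\ell(m_\ell-2)=-(\tau+2)$ and $\sum_\ell(m_\ell-1)(m_\ell-2)=2\tau(\tau-1)$. Since $m_\ell-1\leq\tau$, the latter implies $\sum_{m_\ell\geq2}(m_\ell-2)\geq2(\tau-1)$. So the number $N$ of two-point lines in $\Pi$ satisfies
$$
N=\tau+2+\sum_{m_\ell\geq2}(m_\ell-2)\geq3\tau .
$$

A two-point line consists of a point of $Y$ and an orthogonal point of $L$. A point of $Y$ that is not orthogonal to all of $L$ is orthogonal to at most one point of $L$. Since $3\tau>2\tau+1$, there must be a point $p\in Y$ orthogonal to $L$, and it is unique.

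The other $2\tau$ points of $Y$ lie on at most $2\tau$ two-point lines. So $p$ lies on at least $\tau$ two-point lines, and on at most two longer ones. These longer lines cover $Y\setminus\{p\}$, and each contains at most $\tau$ of its points. There are therefore exactly two of them, $pa_1$ and $pa_2$ with $a_1,a_2\in L$, and each has $\tau+2$ points.

Finally, the lines $L$ and $pa_1$ account for the whole sum $2\tau$ at $a_1$ in Lemma \ref{flats-lemma}(1). So $a_1$ forms a two-point line with, and is orthogonal to, each point of $pa_2$ other than $p$ and $a_2$. Since also $a_1\perp p$, we conclude that $a_1\perp a_2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{short-lemma}]
Here $s(u,v)\in\{0,\frac14\}$ for all distinct points $u,v$. Lemma \ref{flats-lemma}(1) gives $2\tau(\Pi)\leq\tau(\Pi)+2$. So $\tau(\Pi)=2$, the plane $\Pi$ has nine points, and all its lines have three points.

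Consequently the nine projections $P_a$, $a\in\Pi$, have Gram matrix $\frac14(3I+J)$, where $J$ is the all-ones matrix. The inverse of this matrix is $\frac43(I-\frac1{12}J)$. In particular the $P_a$ form a basis of the Hermitian operators on $\Span(\Pi)$, and every such operator $X$ satisfies
\begin{equation}\label{sic-eqn}
\Tr(X^2)=\frac43\Bigl(\sum_a\Tr(XP_a)^2-\frac1{12}\Bigl(\sum_a\Tr(XP_a)\Bigr)^2\Bigr).
\end{equation}

Let $v\in G\setminus\Pi$, put $w=P_\Pi v$ and $q=\|w\|^2$, and let $m$ be the number of points of $\Pi$ not orthogonal to $v$. Since $S_\Pi=3P_\Pi$, we have $3q=m/4$. Taking $X=ww^*$ in \eqref{sic-eqn} gives $m^2/144=m/12-m^2/144$. Thus $m\in\{0,6\}$ and $q\in\{0,\frac12\}$.

Let $p$ be a unit vector of $\Span(G)$ orthogonal to $\Pi$. We have shown that each $v\in G\setminus\Pi$ is parallel to $p$ or has $s(v,p)=\frac12$. The second possibility occurs because $G$ is connected. Then the first cannot occur, because $\frac12\notin\{0,\frac14\}$. Therefore
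$$
\frac{|G|}4=\sum_{v\in G}s(v,p)=\frac{|G|-9}2 ,
$$
so $|G|=18$ and $\tau(G)=7/3$.
\end{proof}

\begin{remark}\label{witting-rmk}
The $40$ root lines of the complex reflection group $G_{32}$ form a configuration of rank four. Its lines have two or four points, and each line has eight covers (see the tables in \cite[Appendix C]{OT92}). It is thus $6$-bounded, and $40=6\binom42+4$. It is not isomorphic to $\D_4(6)$, which has eight-point lines. In rank three, the nine flexes of a smooth cubic give a similar example with $t=2$.
\end{remark}

\section{Column bounds for matrices}

The passage from matrices to excluded lines follows \cite{GNW24,DEPRS25}. The reduction modulo a prime is an argument of Agol \cite{Ago00}.

\begin{lemma}\label{agol-lemma}
Let $W$ be a set of pairwise non-parallel non-zero integer vectors in $\RR^r$, of rank $j\geq2$. Let $C$ be a list of $r-j$ integer vectors which together with $W$ span $\RR^r$. Suppose that $|\det(C,w_1,\ldots,w_j)|<q$ for all $w_1,\ldots,w_j\in W$, where $q$ is prime. Then $|W|\leq(q-1)\binom j2+j$.
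\end{lemma}

\begin{proof}
Let $B$ be a basis of a flat of $W$ of rank $j-2$, and choose one vector outside this flat from each of its covers. For two such vectors $w\neq w'$, the integer $\det(C,B,w,w')$ is non-zero and smaller than $q$ in absolute value. So it is non-zero modulo $q$. The chosen vectors therefore give distinct points of the projective line $\PP(\FF_q^r/\Span(C,B))$, and there are at most $q+1$ of them. Hence $W$ is $(q-1)$-bounded, and Theorem \ref{main-thm}(1) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{column-thm}]
The case $r=1$ is immediate, so assume $r\geq2$.

\smallskip
\noindent(1) The first bound is Lemma \ref{agol-lemma} with $q=p$. For the second, let $W_m$ be the set of primitive integer vectors $w$, taken up to sign, such that $\pm hw$ is a column for some integer $h\geq m$. Then $n\leq\sum_{m\geq1}|W_m|$, and $|W_1|\leq(p-1)\binom r2+r$. The set $W_m$ is empty for $m>\Delta$, so the sets $W_m$ of rank one with $m\geq2$ contribute at most $\Delta$ in total.

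Suppose that $m\geq2$ and that $W_m$ has rank $j\geq2$. Choose $r-j$ columns $C$ which together with $W_m$ span $\RR^r$. The determinants in Lemma \ref{agol-lemma} are then at most $\delta=\lfloor\Delta/m^j\rfloor$ in absolute value, and $\delta\geq1$. By Bertrand's postulate there is a prime $q$ with $\delta<q\leq2\delta$. Hence
$$
|W_m|\leq(2\delta-1)\binom j2+j\leq\delta j^2\leq\frac{\Delta}{m^2}\cdot\frac{j^2}{2^{j-2}}\leq\frac{9\Delta}{2m^2}.
$$
Since $\sum_{m\geq2}m^{-2}<2/3$, these sets contribute at most $3\Delta$.

\smallskip
\noindent(2) Let $B$ be a basis of a flat of rank $r-2$. Choose columns $w_1,\ldots,w_m$ outside this flat, one from each cover, and put $[w,w']=\det(B,w,w')$. For distinct $i,j,l$, the set $B\cup\{w_i,w_j,w_l\}$ carries a unique linear relation up to scale, which therefore has minimal support. Its coefficients at $w_i,w_j,w_l$ are $[w_j,w_l]$, $[w_l,w_i]$, $[w_i,w_j]$. Thus $|[w_i,w_j]|\leq\kappa|[w_i,w_l]|$ for all distinct $i,j,l$.

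Relabel so that $|[w_1,w_2]|$ is maximal. Use $w_1,w_2$ to identify $\RR^r/\Span(B)$ with $\RR^2$, and rescale the bracket so that $[w_1,w_2]=1$. Then
$$
\|w_i\|_\infty=\max\bigl(|[w_i,w_1]|,|[w_i,w_2]|\bigr)\leq1,\qquad |[w_i,w_j]|\geq\|w_i\|_\infty/\kappa\quad(i\neq j).
$$
The $2m$ vectors $\pm w_i/\|w_i\|_\infty$ lie on the boundary of the square $[-1,1]^2$. Two consecutive ones form, with the origin, a triangle of area at least $1/(2\kappa)$. These $2m$ triangles lie in the square and have disjoint interiors, so $m\leq4\kappa$. Theorem \ref{main-thm}(1) with $t=\lfloor4\kappa\rfloor-2$ gives $n\leq(4\kappa-2)\binom r2+r\leq2\kappa r^2$.
\end{proof}

\section{Ordinary lines in complex three-space}

In rank four, Lemma \ref{lines-lemma} gives only linearly many ordinary lines, because tight three-point lines are asymptotically a case of equality. On such lines $s$ is constantly $\frac14$. However, $s$ cannot be close to $\frac14$ on almost all pairs of a large subset of $\CC^4$. We make this quantitative with the second Welch bound \cite{Wel74} and an auxiliary polynomial, in the spirit of \cite{DGS75}. Let
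$$
g(s)=13s-4s^2 .
$$

\begin{lemma}\label{triple-lemma}
Let $u_1,u_2,u_3$ be unit vectors in $\CC^2$. Then $\sum_{i<j}g(s(u_i,u_j))\geq9$.
\end{lemma}

\begin{proof}
Let $\sigma_1,\sigma_2,\sigma_3$ be the elementary symmetric functions of the three numbers $s(u_i,u_j)\in[0,1]$. Since $g(s)\geq9s$ on $[0,1]$, we may assume that $\sigma_1<1$. The operator $S=\sum_iP_{u_i}$ satisfies $3+2\sigma_1=\Tr(S^2)\geq\frac92$, so $\sigma_1\geq\frac34$.

The Gram determinant of the three vectors vanishes:
$$
1-\sigma_1+2\operatorname{Re}\bigl(\langle u_1,u_2\rangle\langle u_2,u_3\rangle\langle u_3,u_1\rangle\bigr)=0 .
$$
Hence $\sigma_3\geq(1-\sigma_1)^2/4$. Newton's inequality $\sigma_2^2\geq3\sigma_1\sigma_3$ then gives $\sigma_2\geq\frac34(1-\sigma_1)$. Therefore
$$
\sum_{i<j}g(s(u_i,u_j))=13\sigma_1-4\sigma_1^2+8\sigma_2\geq9+(4\sigma_1-3)(1-\sigma_1)\geq9 .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{ordinary-thm}]
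(1) View $E$ as a configuration in $\CC^4$. The hypotheses force $n>4$ and say that $E$ is stable of rank four. Put it in radial isotropic position, so that $\sum_{u,v}s(u,v)=n^2/4$.

The operator $T=\sum_v(v\otimes v)(v\otimes v)^*$ has trace $n$ and acts on the ten-dimensional space $\operatorname{Sym}^2\CC^4$. So $\sum_{u,v}s(u,v)^2=\Tr(T^2)\geq n^2/10$, and
$$
\sum_{u,v\in E}g(s(u,v))\leq\frac{13}4n^2-\frac4{10}n^2=\frac{57}{20}n^2 .
$$

We bound the same sum from below. Each diagonal term is $9$, and pairs on ordinary lines contribute non-negative terms. On a line with at least three points, averaging Lemma \ref{triple-lemma} over its triples shows that the mean of $g(s(u,v))$ over distinct pairs is at least $3$. Thus
$$
9n+3\bigl(n(n-1)-2t_2(E)\bigr)\leq\frac{57}{20}n^2,
$$
which rearranges to $t_2(E)\geq n^2/40+n$.

\smallskip
\noindent(2) If $E$ satisfies the hypotheses of (1), we are done since $k\leq n$. Two cases remain.

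\smallskip
\noindent\emph{Case 1: a plane $H$ contains $a\geq3n/4$ points.} Let $b=n-a$, so that $k\leq b\leq n/4$. A point $x\in E\setminus H$ is joined to $E\cap H$ by $a$ distinct lines. At most $b-1$ of them contain a third point of $E$. Hence $t_2(E)\geq b(a-b+1)\geq kn/2$.

\smallskip
\noindent\emph{Case 2: no such plane exists, but a line $L$ contains $a\geq n/2$ points.} Then $n-a>n/4$. For $x\in E\setminus L$, the plane spanned by $L$ and $x$ contains at most $n-k-a-1$ points of $E$ outside $L\cup\{x\}$. Each of them lies on at most one of the $a$ lines joining $x$ to $E\cap L$. So at least $2a-n+k+1>k$ of these lines are ordinary, and $t_2(E)\geq(n-a)k\geq kn/4$.
\end{proof}

\begin{remark}\label{ordinary-rmk}
For $m\geq3$, consider the $n=6m$ points $e_i-\zeta e_j$ of $\PP^3(\CC)$ with $i<j$ and $\zeta^m=1$. At most $n/2$ of them are coplanar and at most $n/6$ are collinear. They span exactly $3m^2=n^2/12$ ordinary lines. So the constant $1/40$ in Theorem \ref{ordinary-thm}(1) cannot be replaced by anything larger than $1/12$.

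For part (2), take the $3m$ points of this set that lie in a coordinate plane. They span no ordinary line. Adding $k$ general points gives a set with at most $n-k$ points in any plane and at most $kn$ ordinary lines.
\end{remark}

\begin{remark}
Three questions are not settled here. We have not classified the extremal matroids of ranks three and four. We have not found the best constant in Theorem \ref{ordinary-thm}. Finally, Theorem \ref{column-thm} leaves a gap between $O(\Delta r^2)$ and the lower bound of order $r^2+\Delta r$ from \cite{LPSX23}. Since Theorem \ref{main-thm} is sharp, narrowing that gap requires more than complex representability and the length of the excluded line.
\end{remark}

\end{document}
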